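\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\pref[1]{(\ref{#1})}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Inn}{\mathsf{Inn}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\|#1\right\|}
\DeclareMathOperator\tw{tw}
\DeclareMathOperator\tr{tr}

\title{Rapid decay for extensions of hyperbolic groups\\ and for subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the rapid decay property is inherited by every extension whose kernel is a nonelementary hyperbolic group, with no assumption on the action or on the distortion of the kernel. Thus all free-by-free and all hyperbolic-by-cyclic groups have rapid decay, as does the automorphism group of any torsion free one-ended hyperbolic group. For subgroups of $\Out(F_n)$ that preserve a free splitting, we reduce rapid decay with respect to the ambient word metric to the same property in lower rank. As applications we obtain rapid decay for polynomially growing subgroups and for stabilizers of complete flags of free factors, and we show that rapid decay for $\Out(F_n)$ implies it for $\Aut(F_n)$.
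\end{abstract}

A finitely generated group $G$ has \emph{rapid decay of degree $s$} if every function $f$ supported in the ball of radius $r \ge 1$ acts by convolution on $\ell^2(G)$ with norm at most $Cr^s\norm{f}_2$. We abbreviate this to RD. Haagerup discovered the property in free groups \cite{Haa79}, and it is an ingredient in the work of Connes and Moscovici on the Novikov conjecture \cite{CM90} and of Lafforgue on the Baum--Connes conjecture \cite{Laf02}. Hyperbolic groups have RD \cite{Jol90,dlH88}, and so do mapping class groups \cite{BM11}. The group $\GL_n(\Z)$ does not when $n \ge 3$, because it contains a solvable group $\Z^2 \rtimes \Z$ in which $\Z^2$ is exponentially distorted \cite{Jol90}.

Whether $\Out(F_n)$ has RD is a well known question; see \cite{Cha17,Sap15}. The results of Handel and Mosher \cite{HM13} give reason for doubt. They showed that $\Out(F_n)$ has exponential Dehn function for all $n \ge 3$, and that stabilizers of free factors of rank at most $n-2$ are exponentially distorted. The mechanism resembles the one in $\Z^2 \rtimes \Z$: an exponentially long word is produced cheaply by conjugating a short word by a power of an automorphism. Our main theorem says that in a free group, and indeed in any nonelementary hyperbolic group, this mechanism never obstructs RD.

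\begin{theorem}\label{TheoremMain}
Let $G$ be a finitely generated group and let $N$ be a normal subgroup which is nonelementary hyperbolic.
\begin{enumerate}
\item\label{ItemKernel} $N$ has RD of degree $14$ with respect to the word length of $G$.
\item\label{ItemExtension} If $G/N$ has RD of degree $s$ then $G$ has RD of degree $s+14$. More generally, if a subgroup of $G/N$ has RD of degree $s$ with respect to the word length of $G/N$, then its preimage has RD of degree $s+14$ with respect to the word length of $G$.
\end{enumerate}
\end{theorem}

We do \emph{not} settle whether $\Out(F_n)$ itself has RD for any $n \ge 3$. What we obtain from Theorem~\ref{TheoremMain} is the following.
\begin{itemize}
\item[$*$] Corollaries~\ref{CorollaryPoly} and~\ref{CorollaryAut} establish RD for iterated extensions of hyperbolic groups, and pass it from $\Out(N)$ to $\Aut(N)$.
\item[$*$] Theorem~\ref{TheoremSplitting} reduces RD for any subgroup of $\Out(F_n)$ that preserves a free splitting to a problem in lower rank.
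\item[$*$] Corollary~\ref{CorollaryFlag} establishes RD for the analogues in $\Out(F_n)$ of unipotent subgroups and of Borel subgroups.
\end{itemize}

\subsection*{Extensions and automorphism groups.}

Induction on the length of a normal series gives:

\begin{corollary}\label{CorollaryPoly}
Let $1=G_0 < G_1 < \cdots < G_k$ be normal subgroups of a finitely generated group $G$. If each $G_i/G_{i-1}$ is nonelementary hyperbolic and $G/G_k$ has RD, then $G$ has RD.
\end{corollary}

In particular, for $N$ nonelementary hyperbolic, a semidirect product $N \rtimes Q$ with $Q$ finitely generated has RD if and only if $Q$ does. This covers all groups $F_n \rtimes F_m$ with $n \ge 2$, and all groups $N \rtimes \Z^m$.

\begin{corollary}\label{CorollaryAut}
Let $N$ be a nonelementary hyperbolic group, for example $F_n$ with $n \ge 2$. If $\Out(N)$ has RD then so does $\Aut(N)$. If $N$ is torsion free and one-ended then $\Aut(N)$ has RD.
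\end{corollary}

\begin{proof}
The group $\Aut(N)$ is finitely generated \cite{DG11}, and $\Inn(N)$ is the quotient of $N$ by its finite center, so Theorem~\ref{TheoremMain} gives the first statement.

For the second, Levitt \cite{Lev05} shows that $\Out(N)$ is virtually $\Z^q \times M$, where $M$ is a central quotient of a finite product of mapping class groups of compact surfaces. These mapping class groups embed in those of closed orientable surfaces, and so they have RD by \cite{BM11}. The permanence properties listed in Section~\ref{SectionRD} now show that $\Out(N)$ has RD.
\end{proof}

\subparagraph{Earlier work.} Jolissaint \cite{Jol90} proved that RD passes to an extension when the action on the kernel, and the defining cocycle, grow polynomially. Garncarek \cite{Gar15} showed that it suffices for the kernel to have RD with respect to the ambient word length. This is the implication \pref{ItemKernel}$\implies$\pref{ItemExtension} of Theorem~\ref{TheoremMain}, so the new content is item~\pref{ItemKernel}.

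Two cases with exponentially distorted kernel were known for special reasons. Gautero and Lustig \cite{GL07} deduced RD for free-by-cyclic groups from relative hyperbolicity, using \cite{DS05}. For a closed surface group $N$ one can use that $\Aut(N)$ is itself a mapping class group. As far as we know, the general case is new even for $F_n \rtimes F_m$.

\subsection*{Stabilizers of free splittings.}

A \emph{free splitting} of $F_n$ is a nontrivial minimal action on a simplicial tree $T$ with trivial edge stabilizers. Let $\Stab[T] < \Out(F_n)$ be the stabilizer of its conjugacy class, and let $\Stab^f[T]$ be the finite index subgroup that acts trivially on the graph $T/F_n$. If $A_1,\ldots,A_k$ represent the conjugacy classes of nontrivial vertex stabilizers, then there are restriction homomorphisms $\Stab^f[T] \to \Out(A_i)$.

We say that a subgroup \emph{has RD in $\Out(F_n)$} if it has RD with respect to the word length of $\Out(F_n)$. For a finitely generated subgroup this implies RD in the usual sense.

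\begin{theorem}\label{TheoremSplitting}
Let $H < \Stab[T]$. If for each $i$ the restriction of $H \cap \Stab^f[T]$ to $A_i$ has RD in $\Out(A_i)$, then $H$ has RD in $\Out(F_n)$.
\end{theorem}

The proof combines Theorem~\ref{TheoremMain} with the theorem of \cite{HM13} that $\Stab[T]$ is undistorted.

\begin{corollary}\label{CorollaryFlag}
The following subgroups have RD in $\Out(F_n)$.
\begin{enumerate}
\item\label{ItemPG} Any finitely generated subgroup all of whose elements grow polynomially.
\item\label{ItemFlag} The simultaneous stabilizer of the conjugacy classes of the standard free factors $F_2 < F_3 < \cdots < F_{n-1}$.
\end{enumerate}
\end{corollary}

For $n \ge 3$ the image in $\GL_n(\Z)$ of the group in item~\pref{ItemFlag} contains $\Z^2 \rtimes \GL_2(\Z)$, and so that image does not have RD.

\subsection*{The proof of rapid decay.}

The usual way to prove RD geometrically is to give each side of a triangle a list of polynomially many points, depending on that side alone, such that the three lists always have a point in common \cite{CR05,BM11,Sap15}. In a free group one lists the vertices of the side, and the common point is the center $c$ of the tripod. This fails for Theorem~\ref{TheoremMain}, because an element of $N$ of length $r$ in $G$ can have length $e^{r}$ in $N$.

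Here is an outline of our substitute when $N$ is free. The reduced word for such an element is very repetitive: it has only $O(r^2L)$ distinct subwords of length $L$. On the other hand it contains no power with exponent larger than $O(r)$. Say that a side is $L$-recurrent if its subword of radius $L$ about $c$ appears again in that side, both before and after $c$. If a side is not $L$-recurrent then $c$ is close to a first or last appearance of a subword. Such appearances are scarce, so this side can locate $c$ to within $O(L)$ using a polynomial list.

Now take the largest scale $L$ at which some side is recurrent. All three sides can locate $c$ to within $O(L)$. The recurrent subword appears in two of the three legs of the tripod, and therefore in all three sides. We choose in advance a sparse random set of words of length $L$, called \emph{markers}, and pick a marker that straddles $c$ inside the recurrent subword. Each side contains a copy of this marker, and so has it on a short list. Each side also runs along a quarter of the straddling copy. The bound on powers leaves only polynomially many places near $c$ for that quarter. Thus all three sides can name the starting point of the straddling copy, although in general that point does not lie on all three.

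\subparagraph{Sources of the ingredients.} The bound on powers is Alibegovi\'c's \cite{Ali02}, which we extend to hyperbolic groups. Describing automorphisms by straight-line programs follows Schleimer \cite{Sch08}, and the resulting count of subwords is a coarse version of a standard lemma on grammar compression \cite{CLL05}. Random markers are a device from string algorithms, close to the synchronizing sets of Kempa and Kociumaka \cite{KK19}.

\subsection*{Contents.}

Section~\ref{SectionPrelim} collects what we need about RD and about hyperbolic groups. Section~\ref{SectionShort} proves the bounds on subwords and on powers. Section~\ref{SectionCentroid} constructs the lists and proves Theorem~\ref{TheoremMain}. Section~\ref{SectionOut}, which uses only the statement of that theorem, proves Theorem~\ref{TheoremSplitting} and Corollary~\ref{CorollaryFlag}.

\section{Preliminaries}
\label{SectionPrelim}

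\subsection{Rapid decay}
\label{SectionRD}

Let $\ell$ be a length function on a group $H$, that is, a nonnegative, symmetric, subadditive function with $\ell(1)=0$. We assume that its balls are finite. RD of degree $s$ with respect to $\ell$ is defined as in the introduction, using the balls of $\ell$. We write $\lambda(f)$ for convolution by $f$, and
$$\Delta(f_1,f_2,f_3) = \sum_{g_1g_2g_3=1} f_1(g_1)f_2(g_2)f_3(g_3)
$$
The three lemmas of this subsection are known. We include their short proofs in order to keep track of degrees.

\begin{lemma}\label{LemmaTrilinear}
$H$ has RD of degree $s$ if and only if there is a constant $C$ such that for all $r \ge 1$ and all nonnegative functions $f_1,f_2,f_3$ supported in the ball of radius $r$,
\begin{equation}\label{EqTrilinear}
\Delta(f_1,f_2,f_3) \le C r^s \norm{f_1}_2\norm{f_2}_2\norm{f_3}_2
\end{equation}
\end{lemma}

\begin{proof}
RD implies~\pref{EqTrilinear} by the Cauchy--Schwarz inequality. Conversely, applying~\pref{EqTrilinear} with radius $2r$ and with $f_3(g)=(f_1*f_2)(g^{-1})$ gives
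$$\norm{f_1*f_2}_2 \le C(2r)^s\norm{f_1}_2\norm{f_2}_2
$$
Let $h$ be nonnegative, symmetric, and supported in the ball of radius $r$, and let $h_k$ be its $2^k$-th convolution power. Then $\norm{h_k}_2 \le C(2^kr)^s\norm{h_{k-1}}_2^2$. Since $\lambda(h)$ is self-adjoint,
$$\norm{\lambda(h)} = \lim_{k\to\infty} \norm{h_k}_2^{1/2^k} \le \norm{h}_2\prod_{k \ge 1}\bigl(C2^{ks}r^s\bigr)^{1/2^k} = C4^sr^s\norm{h}_2
$$
For general $f$, apply this to $h(g)=\abs{f(g)}+\abs{f(g^{-1})}$.
\end{proof}

The next lemma is the form of the centroid criterion \cite{CR05,Sap15} that we shall use.

\begin{lemma}\label{LemmaCentroid}
Let $B \subset H$ be a finite set. Suppose that to each $g \in B$ is assigned a set $I(g) \subset H$ with at most $P$ elements, and that
\begin{equation}\label{EqCentroid}
I(g_1) \,\cap\, g_1I(g_2) \,\cap\, g_1g_2I(g_3) \ne \emptyset
\end{equation}
whenever $g_1,g_2,g_3 \in B$ and $g_1g_2g_3=1$. Then for all nonnegative functions $f_i$ supported in $B$ we have $\Delta(f_1,f_2,f_3) \le P^{3/2}\norm{f_1}_2\norm{f_2}_2\norm{f_3}_2$.
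\end{lemma}

\begin{proof}
Define a matrix indexed by $H$ by setting $K_i(a,b)=f_i(a^{-1}b)$ if $a^{-1}b \in B$ and $a^{-1} \in I(a^{-1}b)$, and $K_i(a,b)=0$ otherwise. Its Hilbert--Schmidt norm is at most $P^{1/2}\norm{f_i}_2$.

Given $g_1,g_2,g_3 \in B$ with product $1$, choose $p$ in the intersection~\pref{EqCentroid} and put $(a,b,c)=(p^{-1},\,p^{-1}g_1,\,p^{-1}g_1g_2)$. The triple $(a,b,c)$ determines the $g_i$, and
$$K_1(a,b)K_2(b,c)K_3(c,a)=f_1(g_1)f_2(g_2)f_3(g_3)
$$
So $\Delta(f_1,f_2,f_3) \le \tr(K_1K_2K_3)$, which is at most the product of the three Hilbert--Schmidt norms.
\end{proof}

\begin{lemma}[\cite{Gar15}]\label{LemmaExtension}
Let $N$ be a normal subgroup of a finitely generated group $G$, and let $Q<G/N$. If $N$ has RD of degree $t$ with respect to the word length of $G$, and $Q$ has RD of degree $s$ with respect to the word length of $G/N$, then the preimage of $Q$ has RD of degree $s+t$ with respect to the word length of $G$.
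\end{lemma}

\begin{proof}
Generate $G/N$ by the images of the generators of $G$, and choose for each $q \in Q$ a lift $\sigma(q)$ of the same length. Given nonnegative functions $f_i$ on the preimage of $Q$, supported in the ball of radius $r$, define $f_i^q(x)=f_i(x\sigma(q))$ for $x \in N$.

Fix $q_1,q_2,q_3$ of length at most $r$ with $q_1q_2q_3=1$, and write $\sigma_i=\sigma(q_i)$. The equation $x_1\sigma_1x_2\sigma_2x_3\sigma_3=1$ can be written
$$x_1 \cdot (\sigma_1x_2\sigma_1^{-1}) \cdot (\sigma_1\sigma_2x_3\sigma_3)=1
$$
The three factors lie in $N$, are injective functions of $x_1,x_2,x_3$ respectively, and have length at most $5r$ when the $f_i^{q_i}(x_i)$ are nonzero. So the terms of $\Delta(f_1,f_2,f_3)$ lying over $(q_1,q_2,q_3)$ sum to at most $C(5r)^t\prod_i\norm{f_i^{q_i}}_2$. Now apply~\pref{EqTrilinear} in $Q$ to the functions $q \mapsto \norm{f_i^q}_2$, whose $\ell^2$ norms are $\norm{f_i}_2$.
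\end{proof}

\paragraph{Permanence properties.} We use the following standard facts, for which see \cite{Jol90,Cha17}. RD passes to subgroups with the restricted length, to finite index overgroups, and to direct products. It persists when $\ell$ is replaced by a length function $\ell'$ with $\ell \le C\ell'$. Finitely generated virtually abelian groups have RD. Finally, RD passes from $G$ to $G/K$ when $K$ is an amenable normal subgroup, because the representation of $G$ on $\ell^2(G/K)$ is weakly contained in the regular representation.

\subsection{Hyperbolic groups}
\label{SectionHyperbolic}

From now until Section~\ref{SectionOut}, $N$ is a nonelementary hyperbolic group with a fixed finite symmetric generating set. We write $d$ for the metric on its Cayley graph, $\abs{g}=d(1,g)$, and $(x \cdot y)_z$ for the Gromov product. Geodesics are edge paths, and their vertices are indexed by consecutive integers.

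An \emph{axis} of an infinite order element $h$ is any geodesic line joining its two fixed points in $\partial N$. Its stable translation length is denoted $\tau(h)$. There are constants $\delta \ge 1$ and $\tau_0>0$ for which the following hold; see \cite{CDP90,BH99}.

\begin{description}
\item[(H1)] Every geodesic triangle has \emph{internal vertices}, one on each side, which are pairwise within distance $\delta$. They cut each side into two \emph{legs}, and the two legs that meet at any corner are within Hausdorff distance $\delta$.
\item[(H2)] If $x,y$ are within distance $D$ of a geodesic $\gamma$, then any geodesic from $x$ to $y$ lies within $D+2\delta$ of $\gamma$. Those of its points that are more than $D+2\delta$ from both $x$ and $y$ lie within $2\delta$ of $\gamma$.
\item[(H3)] If $h$ has infinite order then $\tau(h) \ge \tau_0$. If $o$ is a vertex on an axis of $h$, then $h^ko$ is within $\delta$ of a vertex of that axis whose signed distance from $o$ differs from $k\tau(h)$ by at most $\delta$.
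\item[(H4)] For each $D$ there is $K$ such that if $(x \cdot h^2x)_{hx} \le D$ and $d(x,hx) \ge K$, then $h$ has infinite order and $x$ is within $K$ of every axis of $h$.
\end{description}

The following is our replacement for the notion of a subword.

\begin{definition}
An element $m \in N$ \emph{$D$-occurs} in a geodesic $\gamma$ \emph{at} $p \in N$ if both $p$ and $pm$ are within distance $D$ of $\gamma$. We say that $m$ $D$-occurs in $\gamma$ if it does so at some $p$.
\end{definition}

This notion ignores the orientation of $\gamma$. An element that $D$-occurs in $\gamma$ also $D$-occurs in every translate of $\gamma$.

\section{Elements that are short as automorphisms}
\label{SectionShort}

Fix a finite symmetric subset $\Sigma \subset \Aut(N)$. For each integer $r \ge 1$ let $B_r$ be the set of all $g \in N$ such that conjugation by $g$ is a product of at most $r$ elements of $\Sigma$.

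In this section and the next, $C$ denotes a constant whose value may change from line to line. It may depend on $N$, on its generating set, on $\Sigma$, and on the tolerance $D$ when there is one, but on nothing else.

\begin{proposition}\label{PropShort}
For each $D \ge 0$ there is a constant $C$ such that the following hold for every $r \ge 1$, every $g \in B_r$, and every geodesic $\gamma$ from $1$ to $g$.
\begin{enumerate}
\item\label{ItemSize} Both $\abs{g}$ and the cardinality of $B_r$ are at most $e^{Cr}$.
\item\label{ItemFew} For each $L \ge 1$, at most $Cr^2L$ elements of length $L$ $D$-occur in $\gamma$.
\item\label{ItemSparse} For each $m \ne 1$ and each ball of radius $R \ge \abs{m}$, the number of points of that ball at which $m$ $D$-occurs in $\gamma$ is at most $CrR/\abs{m}$.
\end{enumerate}
\end{proposition}

The proof takes up this section. The bound on the cardinality of $B_r$ holds because $N$ has finite center.

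\subsection{Reduction to images of a fixed element}

Choose infinite order elements $a_1,a_2 \in N$ with no common fixed point in $\partial N$. The quantity $\min_i\,(x \cdot a_ix)_1$ is bounded over all $x \in N$, for otherwise some sequence in $N$ would converge to a point of $\partial N$ fixed by both $a_1$ and $a_2$.

Take $x=g^{-1}$ and translate by $g$. It follows that for one of the elements $a=a_i$, the point $g$ lies at bounded distance from any geodesic $\gamma'$ from $1$ to $gag^{-1}$. By (H2), $\gamma$ lies in a bounded neighborhood of $\gamma'$. So $\abs{g} \le \abs{gag^{-1}}+C$, and each $D$-occurrence in $\gamma$ is a $(D+C)$-occurrence in $\gamma'$.

It therefore suffices to prove the remaining assertions of the proposition with $g$ replaced by $\Phi(a)$, where $a \in \{a_1,a_2\}$ and $\Phi=s_1\cdots s_{r'}$ with $s_i \in \Sigma$ and $r' \le r$. For the rest of Section~\ref{SectionShort} we let $g=\Phi(a)$, and we let $\gamma$ be a geodesic from $1$ to $g$. Each $s_i$ is Lipschitz, so item~\pref{ItemSize} is clear.

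\subsection{Counting subwords}

We prove item~\pref{ItemFew}. For any generator $x$, the element $s_1\cdots s_k(x)$ is a product of boundedly many elements $s_1\cdots s_{k-1}(y)$ with $y$ a generator. Hence there is a sequence $g_1,\ldots,g_M=g$, with $M \le Cr$, in which each term is either a generator or a product of two earlier terms.

Choose geodesics $\gamma_k$ from $1$ to $g_k$, with $\gamma_M=\gamma$. If $g_k$ is a generator put $c_k=1$. If $g_k=g_ig_j$ with $i,j<k$, use (H1) to choose a vertex $c_k$ of $\gamma_k$ such that the part of $\gamma_k$ before $c_k$ lies within $\delta$ of $\gamma_i$, and the part after $c_k$ lies within $\delta$ of $g_i\gamma_j$.

\paragraph{Every segment passes near a translate of some $c_k$.} We claim that for any vertices $x,y$ of $\gamma$ there exist $k$ and $h \in N$ such that $x$ and $y$ are within $M\delta$ of $h\gamma_k$, and
$$d(x,hc_k) \le d(x,y)+3M\delta+1
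$$
Start with $k=M$, $h=1$, and $x'=x$, $y'=y$. Suppose that $x',y'$ are vertices of $h\gamma_k$. If $g_k$ is a generator, or if $hc_k$ lies between $x'$ and $y'$, then stop. Otherwise $x'$ and $y'$ lie on the same side of $hc_k$, so after moving each by at most $\delta$ they both lie on $h\gamma_i$ or both lie on $hg_i\gamma_j$; now repeat. The index decreases at each step, so the process stops after at most $M$ steps, and the claim follows.

\paragraph{The count.} An element of length $L$ that $D$-occurs in $\gamma$ has the form $bw^{\pm1}b'$, where $\abs{b},\abs{b'} \le D$, where $w=\gamma(i)^{-1}\gamma(i+L')$ for some $i$, and where $\abs{L'-L} \le 2D$. So it suffices to show that for each $L'$ there are at most $Cr^2(L'+1)$ such elements $w$.

Let $R$ be an integer with $(M+2)\delta<R \le Cr$. There are at most $2R$ values of $i$ for which the interval $[i-R,\,i+L'+R]$ is not contained in $[0,\abs{g}]$. For any other $i$, apply the claim to $x=\gamma(i-R)$ and $y=\gamma(i+L'+R)$. By (H2), the points $\gamma(i)$ and $\gamma(i+L')$ lie within $2\delta$ of $h\gamma_k$. Therefore $w$ $2\delta$-occurs in $\gamma_k$, at a point $p$ with $d(p,c_k) \le L'+Cr$.

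There are $M$ choices of $k$. Given $k$, there are at most $C(L'+r)$ choices of $p$, since $p$ is near $\gamma_k$. Given $p$, there are boundedly many choices of $pw$, since this point is near $\gamma_k$ and at distance exactly $L'$ from $p$. Altogether there are at most $2R+CM(L'+r) \le Cr^2(L'+1)$ elements $w$, which proves item~\pref{ItemFew}.

\subsection{Bounding powers}

For $x \in N$, let $\tw(x)$ be the largest $k \ge 0$ with the following property: there is an infinite order element $h$, a vertex $o$ on an axis of $h$, and a geodesic from $1$ to $x$, such that $o$ and $h^ko$ are both within $3\delta$ of that geodesic. Put $\tw(x)=0$ if there is no such $k$. This number is finite because $k\tau_0 \le d(o,h^ko) \le \abs{x}+6\delta$. In a free group it is essentially the largest exponent of a power that appears in the word $x$.

The choice of the constant $3\delta$ matters only up to an additive error:

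\begin{lemma}\label{LemmaTrim}
For each $D$ there is $K$ such that if $o$ is a vertex on an axis of $h$, and if $o$ and $h^ko$ are within $D$ of a geodesic from $1$ to $x$, then $\tw(x) \ge k-K$.
\end{lemma}

\begin{proof}
Choose an integer $k_0$ with $k_0\tau_0>D+5\delta$. We may assume that $k \ge 2k_0$. By (H3), the point $h^ko$ is within $\delta$ of a vertex $o'$ of the given axis, and the points $h^{k_0}o$ and $h^{k-k_0}o$ are within $\delta$ of vertices of the segment $[o,o']$ that are more than $D+3\delta$ from its ends. By (H2) those two vertices are within $2\delta$ of the geodesic. Since $h^{k_0}o$ lies on a translate of the axis, which is again an axis of $h$, we get $\tw(x) \ge k-2k_0$.
\end{proof}

\begin{lemma}\label{LemmaTwist}
We have $\abs{\tw(s(x))-\tw(x)} \le C$ for all $s \in \Sigma$ and $x \in N$. In particular $\tw(g) \le Cr$.
\end{lemma}

\begin{proof}
Let $h,o,k$ realize $\tw(x)$. The automorphism $s$ is a quasi-isometry, so it takes each geodesic to within uniformly bounded Hausdorff distance of a geodesic. Hence $s(o)$ is at bounded distance from a vertex $o'$ on an axis of $s(h)$, and both $o'$ and $s(h)^ko'$ are at bounded distance from a geodesic from $1$ to $s(x)$. Lemma~\ref{LemmaTrim} gives $\tw(s(x)) \ge \tw(x)-C$. The opposite inequality follows by applying this to $s^{-1}$.
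\end{proof}

\paragraph{Proof of item~\pref{ItemSparse}.} For each point $p$ at which $m$ $D$-occurs in $\gamma$, choose indices $i(p)$ and $j(p)$ such that $\gamma(i(p))$ is within $D$ of $p$ and $\gamma(j(p))$ is within $D$ of $pm$. We count those $p$ with $j(p) \ge i(p)$. The others are counted in the same way after reversing $\gamma$.

Let $p,p'$ be two such points. Write $i=i(p)$ and $j=j(p)$, and suppose that $t=i(p')-i \ge 0$. We claim that for a suitable constant $K_1$,
\begin{equation}\label{EqGap}
t<K_1 \qquad\text{or}\qquad t \ge \frac{\abs{m}}{Cr}
\end{equation}
We may assume that $K_1 \le t \le \abs{m}/8$.

The element $h=p'p^{-1}$ moves $\gamma(i)$ and $\gamma(j)$ to within $2D$ of $\gamma(i(p'))$ and $\gamma(j(p'))$ respectively. By (H2) there is a constant $C_1$, depending only on $D$ and $\delta$, such that
$$d\bigl(h\gamma(u),\,\gamma(u+t)\bigr) \le C_1 \qquad\text{for } i \le u \le j-t
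$$
So for $i \le u \le j-2t$ the points $\gamma(u)$, $h\gamma(u)$, $h^2\gamma(u)$ are within $2C_1$ of $\gamma(u)$, $\gamma(u+t)$, $\gamma(u+2t)$. If $K_1$ is large enough then (H4) applies to each of these points $\gamma(u)$, with a constant $K$ that does not depend on $K_1$. Thus $h$ has infinite order, $\tau(h) \le t+C_1 \le 2t$, and an axis of $h$ has vertices $o,o'$ within $K+1$ of $\gamma(i)$ and $\gamma(j-2t)$.

Since $\abs{m} \ge 8K_1$, for $K_1$ large we have
$$d(o,o') \ge \abs{m}-2D-2t-2(K+1) \ge \abs{m}/4+\delta
$$
Let $k=\lfloor \abs{m}/8t \rfloor$, so that $k \ge 1$ and $k\tau(h) \le \abs{m}/4$. By (H3), one of the points $h^{\pm k}o$ is within $2\delta$ of the segment $[o,o']$. By (H2) that point is at bounded distance from $\gamma$, as is $o$. Lemmas~\ref{LemmaTrim} and~\ref{LemmaTwist} now give $k \le Cr$, which proves~\pref{EqGap}.

As $p$ varies over a ball of radius $R \ge \abs{m}$, the index $i(p)$ stays in an interval of length $2R+2D$. By~\pref{EqGap}, a maximal $K_1$-separated set of these indices has at most $CrR/\abs{m}$ elements. Each of them accounts for boundedly many points $p$. This completes the proof of Proposition~\ref{PropShort}. \qed

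\section{Centroids}
\label{SectionCentroid}

In this section we construct the lists to which Lemma~\ref{LemmaCentroid} will be applied.

\begin{theorem}\label{TheoremCentroid}
For each $r \ge 1$ there are sets $I(g) \subset N$, one for each $g \in B_r$, each having at most $Cr^9$ elements, such that
$$I(g_1) \,\cap\, g_1I(g_2) \,\cap\, g_1g_2I(g_3) \ne \emptyset
$$
whenever $g_1,g_2,g_3 \in B_r$ and $g_1g_2g_3=1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{TheoremMain}]
Let $\Sigma$ consist of the automorphisms of $N$ given by conjugation by the generators of $G$ and their inverses. Every element of $N$ of length at most $r$ in $G$ lies in $B_r$. Theorem~\ref{TheoremCentroid} and Lemma~\ref{LemmaCentroid} give inequality~\pref{EqTrilinear} for $N$ with $s=27/2$. Item~\pref{ItemKernel} follows from Lemma~\ref{LemmaTrilinear}, and item~\pref{ItemExtension} then follows from Lemma~\ref{LemmaExtension}.
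\end{proof}

We turn to the proof of Theorem~\ref{TheoremCentroid}. Fix $r$, and for each $g \in B_r$ fix a geodesic $\gamma_g$ from $1$ to $g$. A \emph{scale} is a power of $2$ that is at least $8$. We write $\gamma[i,j]$ for the subsegment of $\gamma$ from $\gamma(i)$ to $\gamma(j)$.

\subsection{Recurrence and landmarks}

\begin{definition}
Let $\gamma=\gamma_g$ and let $L$ be a scale. The vertex $\gamma(i)$ is \emph{$L$-recurrent} if $L \le i \le \abs{g}-L$, and if the element
$$w(i,L)=\gamma(i-L)^{-1}\gamma(i+L)
$$
$2\delta$-occurs both in $\gamma[0,i]$ and in $\gamma[i,\abs{g}]$. We use the same term for the corresponding vertex of any translate of $\gamma$.
\end{definition}

\begin{lemma}[Landmarks]\label{LemmaLandmarks}
For each $g \in B_r$ and each scale $L$ there is a set $E_L(g)$ of at most $Cr^3$ vertices of $\gamma_g$ such that every vertex of $\gamma_g$ that is not $L$-recurrent is within $10L$ of $E_L(g)$.
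\end{lemma}

\begin{proof}
Write $\gamma=\gamma_g$. Put the two endpoints of $\gamma$ in $E_L(g)$, so that we need only consider indices $i$ with $10L<i<\abs{g}-10L$. Call such an index \emph{fresh} if $w(i,L)$ does not $2\delta$-occur in $\gamma[0,i]$. We show that a maximal $10L$-separated set $J$ of fresh indices has at most $Cr^3$ elements. The same argument applies after reversing $\gamma$, and the lemma follows.

For each $i \in J$ let
$$W_i=\bigl\{\gamma(u)^{-1}\gamma(u+4L) \bigm| i-3L \le u \le i-L\bigr\}
$$
Each of the segments $\gamma[u,u+4L]$ appearing here contains $\gamma[i-L,i+L]$. By Proposition~\ref{PropShort}~\pref{ItemSparse}, a given element of $W_i$ arises from at most $Cr$ values of $u$. So $W_i$ has at least $L/Cr$ elements.

The sets $W_i$ are pairwise disjoint. For suppose that $i'<i$ are in $J$, and that the parameters $u'$ and $u$ give the same element of $W_{i'}$ and $W_i$. Then some translate of $\gamma[u,u+4L]$ has the same endpoints as $\gamma[u',u'+4L]$, and by (H2) it lies within $2\delta$ of that segment. Since $u'+4L \le i'+3L \le i$, it follows that $w(i,L)$ $2\delta$-occurs in $\gamma[0,i]$. This contradicts freshness of $i$.

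By Proposition~\ref{PropShort}~\pref{ItemFew}, the union of the $W_i$ has at most $Cr^2L$ elements. Therefore $J$ has at most $Cr^3$ elements.
\end{proof}

\subsection{Markers}

The landmarks of $\gamma_g$ depend on all of $\gamma_g$. In order for different sides of a triangle to agree on a point, we also need choices that are made in the same way for all $g \in B_r$.

\begin{lemma}[Markers]\label{LemmaMarkers}
For each scale $L$ there is a set $\M_L$ of elements of $N$ of length $L$ such that for every $g \in B_r$:
\begin{enumerate}
\item\label{ItemDense} For each $i$ with $L \le i \le \abs{g}-L$ there is an index $u$ such that
$$i-\tfrac{2}{3}L \le u \le i-\tfrac{1}{3}L \qquad\text{and}\qquad \gamma_g(u)^{-1}\gamma_g(u+L) \in \M_L
$$
\item\label{ItemRare} At most $Cr^4$ elements of $\M_L$ $5\delta$-occur in $\gamma_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K \ge 1$ be a constant, to be chosen. Put each element of length $L$ into $\M_L$ independently with probability $\rho=\min\{1,\,Kr^2/L\}$. In this proof the constants $C$ do not depend on $K$.

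Fix $g$ and $i$ as in item~\pref{ItemDense}. There are at least $L/4$ indices $u$ in the stated range. By Proposition~\ref{PropShort}~\pref{ItemSparse} they give at least $L/Cr$ distinct elements. The probability that none of them is chosen is zero if $\rho=1$, and is otherwise at most $e^{-Kr/C}$. By Proposition~\ref{PropShort}~\pref{ItemSize} there are at most $e^{Cr}$ pairs $(g,i)$. So for $K$ large enough, item~\pref{ItemDense} fails with probability less than $1/2$.

Next fix $g$. By Proposition~\ref{PropShort}~\pref{ItemFew}, the number of elements of $\M_L$ that $5\delta$-occur in $\gamma_g$ is a binomial random variable whose mean is at most $\mu=CKr^4$, where we take $C \ge 1$. By Chernoff's bound it exceeds $6\mu$ with probability at most $2^{-6\mu}$. There are at most $e^{Cr}$ elements $g$. So for $K$ large enough, the probability that some $g$ has more than $6\mu$ such elements is less than $1/2$.

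Fixing $K$, independently of $r$ and $L$, we conclude that some choice of $\M_L$ satisfies both items.
\end{proof}

For each $m \in \M_L$, choose a geodesic from $1$ to $m$ and use it to factor
$$m=m^-\,m^0\,m^+, \qquad \abs{m^-}=\abs{m^+}=L/4, \quad \abs{m^0}=L/2
$$

\subsection{The lists}

\paragraph{Defining $I(g)$.} For $g \in B_r$, the set $I(g)$ consists of the following points $p \in N$.
\begin{description}
\item[(I1)] All $p$ within distance $80+\delta$ of $E_8(g)$.
\item[(I2)] All $p$ for which there is a scale $L$ and an element $m \in \M_L$ such that:
\begin{itemize}
\item $m$ $5\delta$-occurs somewhere in $\gamma_g$;
\item $p$ is within distance $21L+\delta$ of $E_{2L}(g)$; and
\item either $m^-$ $5\delta$-occurs in $\gamma_g$ at $p$, or $m^+$ $5\delta$-occurs in $\gamma_g$ at $pm^-m^0$.
\end{itemize}
\end{description}

\paragraph{The size of $I(g)$.} There are at most $Cr^3$ points of type (I1).

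For type (I2), the first condition forces $L \le \abs{g}+10\delta$, so by Proposition~\ref{PropShort}~\pref{ItemSize} there are at most $Cr$ choices of $L$. Given $L$, there are at most $Cr^4$ choices of $m$ by Lemma~\ref{LemmaMarkers}~\pref{ItemRare}, and at most $Cr^3$ choices of a nearby landmark in $E_{2L}(g)$ by Lemma~\ref{LemmaLandmarks}. Given these, either $p$ or $pm^-m^0$ is an occurrence of a specified element of length $L/4$, lying in the ball of radius $22L+\delta$ about that landmark. By Proposition~\ref{PropShort}~\pref{ItemSparse} there are at most $Cr$ such occurrences. So $I(g)$ has at most $Cr^9$ elements.

\paragraph{The three lists meet.} Let $g_1,g_2,g_3 \in B_r$ with $g_1g_2g_3=1$. Put $x_1=1$, $x_2=g_1$, and $x_3=g_1g_2$, and consider the geodesic triangle with sides $\sigma_j=x_j\gamma_{g_j}$. Let $c_j \in \sigma_j$ be its internal vertices. We must find a point that lies in $x_jI(g_j)$ for all three values of $j$.

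Suppose first that no $c_j$ is $L$-recurrent in $\sigma_j$ for any scale $L$. By Lemma~\ref{LemmaLandmarks}, each $c_j$ is within distance $80$ of $x_jE_8(g_j)$. Since $d(c_1,c_j) \le \delta$, the point $c_1$ lies in all three sets $x_jI(g_j)$ by (I1).

Otherwise, let $L$ be the largest scale for which some $c_j$ is $L$-recurrent in $\sigma_j$. After cyclically permuting the $g_j$, which only translates the triangle, we may assume that $c_1=\sigma_1(i)$ is $L$-recurrent. Apply Lemma~\ref{LemmaMarkers}~\pref{ItemDense} to get an index $u$, and put
$$p=\sigma_1(u), \qquad m=\sigma_1(u)^{-1}\sigma_1(u+L) \in \M_L
$$
We check that the three conditions of (I2) hold for the point $x_j^{-1}p$ and the geodesic $\gamma_{g_j}$, for each $j$. Let $\alpha$ be the leg of $\sigma_1$ before $c_1$, and let $\beta$ be the leg after $c_1$. By (H1), $\alpha$ lies within $\delta$ of $\sigma_3$ and $\beta$ lies within $\delta$ of $\sigma_2$.

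\emph{The marker occurs in every side.} Since $c_1$ is $L$-recurrent, some translate of $\sigma_1[i-L,i+L]$ has both of its endpoints within $2\delta$ of $\alpha$. By (H2) that translate lies within $4\delta$ of $\alpha$. The segment $\sigma_1[i-L,i+L]$ contains $\sigma_1[u,u+L]$, so $m$ $4\delta$-occurs in $\alpha$. For the same reason it $4\delta$-occurs in $\beta$. Hence $m$ $5\delta$-occurs in each of $\sigma_1,\sigma_2,\sigma_3$.

\emph{The point $p$ is near a landmark of every side.} By maximality of $L$, no $c_j$ is $2L$-recurrent. So $c_j$ is within $20L$ of $x_jE_{2L}(g_j)$. Also $d(p,c_j) \le d(p,c_1)+\delta \le L+\delta$.

\emph{Every side runs along a quarter of the marker.} The $p$-translate of the chosen geodesic from $1$ to $m$ has the same endpoints as $\sigma_1[u,u+L]$. By (H2), vertices of these two geodesics at equal distances from $p$ are within $4\delta$ of each other. Therefore
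$$d\bigl(pm^-,\,\sigma_1(u+\tfrac{1}{4}L)\bigr) \le 4\delta \qquad\text{and}\qquad d\bigl(pm^-m^0,\,\sigma_1(u+\tfrac{3}{4}L)\bigr) \le 4\delta
$$
The choice of $u$ gives $u+\frac14L<i<u+\frac34L$. So $m^-$ $4\delta$-occurs in $\alpha$ at $p$, and hence it $5\delta$-occurs at $p$ in both $\sigma_1$ and $\sigma_3$. Likewise $m^+$ $4\delta$-occurs in $\beta$ at $pm^-m^0$, and hence it $5\delta$-occurs at that point in $\sigma_2$.

Thus $p \in x_jI(g_j)$ for $j=1,2,3$. This completes the proof of Theorem~\ref{TheoremCentroid}. \qed

\section{Subgroups of $\Out(F_n)$}
\label{SectionOut}

\subsection{Proof of Theorem~\ref{TheoremSplitting}}

We use two facts about the stabilizer of a free splitting $T$. For a nonabelian free group $A$, let $\Aut^M(A)<\Aut(A)^M$ be the group of $M$-tuples of automorphisms that all have the same outer class.
\begin{description}
\item[(S1)] \cite{HM13} The subgroup $\Stab[T]$ is finitely generated and undistorted in $\Out(F_n)$.
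\item[(S2)] \cite{HM13,Lev05} The group $\Stab^f[T]$ is a direct product $\Gamma_1\times\cdots\times\Gamma_k$ of finitely generated groups, and restriction to $A_i$ factors through $\Gamma_i$. If $A_i$ is nonabelian then $\Gamma_i=\Aut^{M_i}(A_i)$, where $M_i$ is the valence of the corresponding vertex of $T/F_n$, and restriction is the natural map to $\Out(A_i)$. If $A_i$ is cyclic then $\Gamma_i$ is virtually abelian.
\end{description}

Let $H^f=H \cap \Stab^f[T]$, and let $H_i<\Out(A_i)$ be its restriction to $A_i$. Let $\widehat H_i$ be the preimage of $H_i$ in $\Gamma_i$. We claim that $\widehat H_i$ has RD with respect to the word length of $\Gamma_i$.

If $A_i$ is cyclic this follows from (S2). Otherwise, apply Theorem~\ref{TheoremMain}~\pref{ItemExtension} with $G=\Aut(A_i)$ and $N=\Inn(A_i)$. We conclude that the preimage $\widetilde H_i$ of $H_i$ in $\Aut(A_i)$ has RD with respect to the word length of $\Aut(A_i)$. The group $\widehat H_i$ is a subgroup of $(\widetilde H_i)^{M_i}$, so it has RD with respect to the word length of $\Aut(A_i)^{M_i}$. On $\Gamma_i$, that length is at most a constant multiple of the word length of $\Gamma_i$, and the claim follows.

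Since $H^f$ is a subgroup of $\widehat H_1\times\cdots\times\widehat H_k$, it has RD with respect to the word length of $\Stab^f[T]$. By (S1) this is comparable to the length restricted from $\Out(F_n)$. Finally, $H^f$ has finite index in $H$. \qed

\subsection{Proof of Corollary~\ref{CorollaryFlag}}

Both items are proved by induction on $n$. For $n \le 2$ the group $\Out(F_n)$ is virtually free, so all of its subgroups have RD in $\Out(F_n)$. Assume that $n \ge 3$.

\paragraph{Polynomial growth.} Let $H$ be as in item~\pref{ItemPG}. By the Kolchin theorem of Bestvina, Feighn and Handel \cite{BFH05}, a finite index subgroup of $H$ preserves a free splitting $T$. The restrictions of $H \cap \Stab^f[T]$ to the vertex groups of $T$ are finitely generated groups of polynomially growing outer automorphisms of free groups of smaller rank. By induction they satisfy the hypothesis of Theorem~\ref{TheoremSplitting}. So $H \cap \Stab[T]$ has RD in $\Out(F_n)$, and therefore so does $H$.

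\paragraph{Flags.} Let $H$ be the group of item~\pref{ItemFlag}. It is shown in \cite{HM13} that the stabilizer of the conjugacy class of $F_{n-1}$ equals $\Stab[T]$, where $T/F_n$ is a single loop with vertex group $F_{n-1}$.

Represent an element of $H$ by an automorphism $\Phi$ that preserves $F_{n-1}$. For each $2 \le j<n-1$ we have $\Phi(F_j)=xF_jx^{-1}$ for some $x$, and $x \in F_{n-1}$ because $F_{n-1}$ is malnormal. So the restriction of $H$ to $F_{n-1}$ lies in the corresponding group of rank $n-1$. Induction and Theorem~\ref{TheoremSplitting} complete the proof. \qed

\subparagraph{Remark.} Theorem~\ref{TheoremSplitting} shows that if $n$ is the least rank in which $\Out(F_n)$ fails to have RD, then the stabilizer of every free splitting still has RD in $\Out(F_n)$. A natural route to the full question would be an analogue of Theorem~\ref{TheoremCentroid} in which the lists consist of free splittings near the sides of a triangle in $\Out(F_n)$. We have not proved such a statement.

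\end{document}
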